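\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{definition}{Definition}

\title{Trapping obstacles without periodic rays}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Must a smooth mirror body that traps a light ray also have a periodic ray? We show that the answer is negative in every dimension $n\ge3$, even for bodies diffeomorphic to a ball. The trapped rays can carry any prescribed reversible binary subshift, for instance an aperiodic one of positive entropy. For $n\ge4$ there is a counterexample with nonsingular algebraic boundary. In the plane the answer is positive: every trapping body has a periodic ray with two reflections.
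\end{abstract}

\section{Introduction}

The scattering of waves by an obstacle depends on the billiard trajectories that stay near it forever. Such trajectories prevent uniform decay of the local energy \cite{Ralston}. Much of the finer information, such as the singularities of the wave trace, is expressed through the periodic trajectories alone \cite{BGR,PS}. This raises the question of whether trapping can occur without periodic trajectories.

By an \emph{obstacle} we mean a compact domain $K\subset\R^n$, not necessarily connected, with $C^\infty$ boundary and connected complement $\Omega$. The unit normal to $\partial K$ pointing into $\Omega$ is denoted by $\nu$. A light ray may touch $\partial K$ or glide along it, so we use a broad definition.

\begin{definition}\rm
A \emph{ray} is a Lipschitz curve $\gamma:\R\to\overline\Omega$ such that $|\gamma'|=1$ almost everywhere and, in the sense of distributions,
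\[
\gamma''=\nu(\gamma)\,m ,
\]
where $m\ge0$ is a locally finite measure concentrated on $\gamma^{-1}(\partial K)$. A ray is \emph{trapped} if its image is bounded. An obstacle is \emph{trapping} if it has a trapped ray.
\end{definition}

A ray has unit one-sided velocities at every moment, and the atoms of $m$ are the transversal specular reflections. We call a ray \emph{polygonal} if $m$ has discrete support; the points of reflection are then its \emph{vertices}. The generalized geodesics of Melrose and Sj\"ostrand \cite{MS} are rays in the above sense.

\medskip
\noindent\textbf{Question.} Does every trapping obstacle have a periodic ray?
\medskip

This is the obstacle version of a question of W.~Craig about Riemannian metrics (see \cite{BR,GRZ}). The closest earlier results known to us are the following.

$\bullet$ For $n\ge4$ there is a metric on $\R^n$, Euclidean outside a compact set, that has bounded geodesics and no closed ones (Bangert and R\"ottgen \cite{BR}).

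$\bullet$ For Reeb flows that are standard outside a compact set, trapped orbits force periodic ones in $\R^3$ \cite{EH}, but not in higher dimensions \cite{GRZ}. The invariant set in the counterexample can be of Denjoy type \cite{AIK}.

$\bullet$ Systems of mirrors can trap aperiodic rays \cite{MSZ}, and families of rays of codimension one \cite{OM}. These results do not exclude periodic rays.

$\bullet$ A disconnected obstacle always has a periodic ray, namely a shortest segment between different components. Outside three or more strictly convex bodies satisfying the no-eclipse condition, periodic rays are dense in the trapped set \cite{Ikawa,PS}.

The examples in \cite{BR,GRZ,AIK} are made by changing the flow throughout a region. In a billiard the motion between reflections is fixed, and only a hypersurface can be chosen. We answer the question in all dimensions.

\begin{theorem}\label{t1}
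For every $n\ge3$ there is a trapping obstacle in $\R^n$ that is diffeomorphic to a closed ball and has no periodic ray. If $n\ge4$, its boundary can be taken to be the nonsingular zero set of a polynomial.
\end{theorem}

\begin{theorem}\label{t2}
Every trapping obstacle in $\R^2$ has a periodic ray with two reflections per period.
\end{theorem}

In odd dimensions, the Poisson relation \cite{BGR,PS} says that the nonzero singularities of the Dirichlet wave trace are among the periods of generalized geodesics. So for the obstacles of Theorem~\ref{t1} this trace is smooth away from $t=0$, although the local energy has no uniform rate of decay \cite{Ralston}.

We do not know whether an example with real analytic boundary exists in $\R^3$. Theorem~\ref{t1} is proved in Sections 2--6, and Theorem~\ref{t2} in Section~7.

\section{A stronger form of Theorem \ref{t1} and the idea of its proof}

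A \emph{reversible subshift} is a nonempty closed set $Y\subset\{+,-\}^{\Z}$ that is invariant under the shift and under the reversal $(\omega_k)\mapsto(\omega_{-k})$. We prove the following two statements.

\begin{theorem}\label{t3}
Let $n\ge3$ and let $Y$ be a reversible subshift. There is an obstacle in $\R^n$, diffeomorphic to a ball, whose trapped rays are all polygonal, and for which the billiard flow on the trapped rays is a suspension over the shift on $Y$.
\end{theorem}

\begin{theorem}\label{t4}
Let $n\ge4$. There is an obstacle in $\R^n$, diffeomorphic to a ball and bounded by the nonsingular zero set of a polynomial, whose trapped rays fill two invariant two-dimensional tori in the phase space. On each torus the flow is a suspension over an irrational rotation.
\end{theorem}

To obtain Theorem~\ref{t1}, take for $Y$ the union of an infinite minimal subshift and its reversal. It has no periodic points. By \cite{Gr} it can have positive topological entropy.

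The plan is as follows. Write points of $\R^n$ as $(x,z)$, with $x\in\R^{n-1}$, and regard $z$ as the height. If the walls of the obstacle are tilted upward, each reflection increases the vertical velocity, and every ray escapes. We make the walls exactly vertical on a closed set $\Sigma$ in the hyperplane $z=0$, called the \emph{marked set}. A ray can then be trapped only if it is horizontal and all its reflections occur on $\Sigma$.

The marked set may be an arbitrary closed subset of the boundary of the horizontal section, for instance a Cantor set. This allows us to keep some of the rays of the section and to expel the others. The remaining difficulty is that a periodic ray might pass through points that were marked for the sake of other rays. We exclude this by inserting a flat mirror at which different trapped rays never meet.

Monotone quantities are a classical tool in obstacle scattering, going back to Morawetz \cite{Mor}. A monotone quantity that degenerates on the desired invariant set also underlies the examples in \cite{BR,GRZ}.

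\section{Two lemmas on rays}

\begin{lemma}\label{l1}
Let $\gamma$ be a ray and let $p=\gamma(t_0)$.

{\rm(a)} Suppose that $h$ is an affine function and $h\circ\gamma$ has a local maximum at $t_0$. Suppose also that either $p\in\Omega$ or $\ip{\nabla h}{\nu(p)}>0$. Then near $t_0$ we have $m=0$ and $h\circ\gamma$ is constant.

{\rm(b)} Suppose that $p\in\partial K$, and that $f$ is smooth and convex near $p$ with $\ip{\nabla f(p)}{\nu(p)}>0$. If near $t_0$ we have $f\circ\gamma\ge0$ and $m$ is concentrated on the zeros of $f\circ\gamma$, then near $t_0$ the support of $m$ is finite.
\end{lemma}

\begin{proof}
(a) Near $t_0$ we have $(h\circ\gamma)''=\ip{\nabla h}{\nu}m\ge0$. A convex function with an interior maximum is constant, and then $m=0$.

(b) Near $t_0$ we have $(f\circ\gamma)''\ge cm$ with $c>0$. The zeros of the nonnegative convex function $f\circ\gamma$ form an interval. Inside this interval $m=0$, so $m$ is concentrated on its endpoints.
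\end{proof}

\begin{lemma}\label{l2}
Let $\gamma$ be a trapped ray.

{\rm(a)} If $m$ is concentrated on $\gamma^{-1}(S)$ for a compact set $S$, then $\gamma$ lies in $\conv S$.

{\rm(b)} The ray $\gamma$ lies in the interior of $\conv K$.

{\rm(c)} Every point of the closure $\Gamma$ of $\gamma(\R)$ lies on a ray contained in $\Gamma$.
\end{lemma}

\begin{proof}
(a) Let $h$ be affine and $h\le0$ on $S$. On a maximal interval where $h\circ\gamma>0$, the motion is straight and uniform. The interval is finite, because $\gamma$ is bounded. The affine function $h\circ\gamma$ then vanishes at both of its ends, which is impossible.

(b) Let $h$ be affine and nonconstant, with $\max_Kh=0$. By (a), $h\circ\gamma\le0$. At the points of $K$ where $h=0$ we have $\nu=\nabla h/|\nabla h|$. By Lemma~\ref{l1}(a), the zero set of $h\circ\gamma$ is open as well as closed, and $m=0$ on it. If it were nonempty, $\gamma$ would be a whole straight line.

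(c) Extend $\nu$ to a smooth compactly supported vector field $N$. The derivative of the bounded function $\ip{\gamma'}{N(\gamma)}$ equals $m$ plus a bounded function. Hence $m(J)\le C(1+|J|)$ for every interval $J$.

By Helly's theorem, every sequence of time translates of $\gamma$ has a subsequence along which the curves converge locally uniformly, the velocities converge almost everywhere, and the measures converge weakly. The limit is a ray contained in $\Gamma$.
\end{proof}

The proof of (c) also shows that a ray bounded only for $t\ge0$ gives rise to a trapped ray. So our notion of a trapping obstacle is the usual one.

\section{Constructing an obstacle over a marked set}

We identify $\R^{n-1}$ with the hyperplane $z=0$, and write $\nu_z$ for the vertical component of $\nu$.

\begin{definition}\rm
Let $\Sigma\subset\partial K\cap\{z=0\}$ be closed. The obstacle $K$ is \emph{tilted off $\Sigma$} if $\nu_z=0$ on $\Sigma$, and every other point of $\partial K$ either satisfies $\nu_z>0$ or lies on the boundary of $\conv K$.
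\end{definition}

\begin{lemma}\label{l3}
If $K$ is tilted off $\Sigma$, then every trapped ray lies in the hyperplane $z=0$, and its measure $m$ is concentrated on $\gamma^{-1}(\Sigma)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l2}(b), a trapped ray meets $\partial K$ only at points where $\nu_z\ge0$. Thus $(z\circ\gamma)''=\nu_zm\ge0$. A bounded convex function on $\R$ is constant, so $\nu_zm=0$, and $m$ is concentrated on $\gamma^{-1}(\Sigma)$. Since $\gamma$ is bounded, $m\ne0$. Hence the constant height is $0$.
\end{proof}

\begin{lemma}\label{l4}
Let $G,P\in C^\infty(\R^{n-1})$ satisfy the following conditions:
\begin{itemize}
\item $G(x)=|x|^2$ outside a compact set;
\item $P$ is nonnegative and bounded, and $\Sigma=P^{-1}(0)$ is compact;
\item $G=0$ and $\nabla G\ne0$ on $\Sigma$.
\end{itemize}
Then there is $F\in C^\infty(\R^n)$, with regular value $0$, such that
\begin{equation}\label{eq:F}
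F(x,z)=G(x)+zP(x)+z^3\qquad\text{for } z\ge-1,
\end{equation}
and $K=\{F\le0\}$ is an obstacle diffeomorphic to a ball and tilted off $\Sigma$.
\end{lemma}

\begin{proof}
Let $F_1=G+zP+z^3$, and put
\[
F_0=|x|^2+(z+3)^2-R^2,\qquad B=\{F_0\le0\}.
\]
The functions $G-|x|^2$ and $P$ are bounded. So for large $R$ we have $F_1>F_0$ when $-2\le z\le-1$, and the bounded set $\{F_1\le0,\ z\ge-1\}$ lies in the ball $B$.

Take a smooth nondecreasing function $\chi(z)$ equal to $0$ for $z\le-2$ and to $1$ for $z\ge-1$. Put $F=F_0+\chi(F_1-F_0)$. Then $K\subset B$, and
\[
\partial_zF=\chi'\,(F_1-F_0)+2(1-\chi)(z+3)+\chi\,(P+3z^2).
\]
For $z>-3$ this is positive, except on $\Sigma$, where $\nabla F=(\nabla G,0)\ne0$. For $z\le-3$ the boundary of $K$ is part of the sphere $\partial B$, and so lies on the boundary of $\conv K$. Thus $0$ is a regular value, and the tilting condition holds.

For $0<s\le1$, the function $(1-s)F+sF_0$ has positive $z$-derivative for $z>-3$. It equals $F_0$ for $z\le-2$, and it is positive outside $B$. So $0$ is a regular value for all $s\in[0,1]$, and an ambient isotopy carries $K$ to $B$. In particular, the complement of $K$ is connected.
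\end{proof}

The obstacles with $s>0$ in this isotopy are tilted off the empty set. By Lemma~\ref{l3}, $K$ is therefore a $C^\infty$ limit of nontrapping obstacles.

\begin{lemma}\label{l5}
In the setting of Lemma~\ref{l4}, suppose that near $\Sigma$ the functions $G,P$ coincide with polynomials $G_*,P_*$. Suppose also that $P_*\ge0$, that $P_*^{-1}(0)=\Sigma$, and that $P_*\to\infty$ at infinity. Then there are polynomials $\tilde F$, arbitrarily $C^2$-close to $F$ on a fixed neighborhood of $B$ and positive outside it, such that:
\begin{itemize}
\item $\tilde F=0$ and $\nabla\tilde F=\nabla F$ on $\Sigma$;
\item $0$ is a regular value of $\tilde F$, and $\tilde K=\{\tilde F\le0\}$ is an obstacle diffeomorphic to a ball and tilted off $\Sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\rho$ be the distance to the center of $B$. Put
\[
Q=P_*+z^2,\qquad F_*=G_*+zP_*+z^3 .
\]
The function $H=(F-F_*)/Q^2$ is smooth, because it vanishes near the zero set $\Sigma$ of $Q$. Choose a polynomial $H_1$ that is $C^2$-close to $H$ on $\{\rho\le4R\}$. For a large integer $k$ put
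\[
\tilde H=H_1+\Big(\frac{\rho}{3R}\Big)^{2k},\qquad
\tilde F=F_*+Q^2\tilde H=F+Q^2(\tilde H-H).
\]

The polynomial $\tilde F$ is $C^2$-close to $F$ on $\{\rho\le2R\}$. It is positive for $2R\le\rho\le4R$, since $F>0$ there and the term involving $k$ is positive. For large $k$ this term dominates on $\{\rho\ge4R\}$, so $\tilde F$ is positive there too. Hence $0$ is a regular value, and $\tilde K$ is a small deformation of $K$. The values and gradients on $\Sigma$ are unchanged.

Near $\Sigma$ we have
\[
\partial_z\tilde F=P_*+3z^2+4zQ(\tilde H-H)+Q^2\partial_z(\tilde H-H)\ge Q/2 .
\]
On the rest of $\{\rho\le2R,\ z\ge-5/2\}$ the derivative $\partial_zF$ has a positive lower bound, so $\partial_z\tilde F>0$ there.

It remains to consider a point $p\in\partial\tilde K$ at height at most $-5/2$. We claim that $\ip{\nabla\tilde F(p)}{q-p}\le0$ for all $q\in\tilde K$. If $q$ has height at most $-2$, this follows from the convexity of $\tilde F$ on $\{\rho\le2R,\ z\le-2\}$, where it is $C^2$-close to $F_0$. Otherwise $|q-p|\ge1/2$, and
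\[
\ip{\nabla F_0(p)}{q-p}=F_0(q)-F_0(p)-|q-p|^2\le-\tfrac14+o(1)
\]
as the approximation improves. The claim follows, since $\nabla\tilde F(p)$ is close to $\nabla F_0(p)$. Thus $p$ lies on the boundary of $\conv\tilde K$.
\end{proof}

\section{Constructing a marked set with prescribed dynamics}

In this section we prove Theorem~\ref{t3}. We first work in a plane with coordinates $(u,w)$. Let $A,B_+,B_-$ be the discs of small radius $\varepsilon$ centered at
\[
a=(0,-1),\qquad b_+=(3,2),\qquad b_-=(-3,2).
\]
The coding in the next lemma is a standard fact for dispersing billiards \cite{Ikawa}. We include a proof because we need the rate of contraction.

\begin{lemma}\label{l6}
Let $\varepsilon$ be small enough. For every $\omega\in\{+,-\}^\Z$ there is a unique billiard trajectory outside the three discs with successive transversal reflections at points
\[
p_{2k}\in\partial A,\qquad p_{2k+1}\in\partial B_{\omega_k}\qquad(k\in\Z).
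\]
These points depend continuously on $\omega$. Let $L(\omega)$ be the line through $p_0$ and $p_1$. For almost every $\tau\in\R$, the lines $L(\omega)$ meet the line $w=\tau$ at pairwise distinct points.
\end{lemma}

\begin{proof}
Put $c_{2k}=a$ and $c_{2k+1}=b_{\omega_k}$, and write $p_j=c_j+\varepsilon e_j$ with $|e_j|=1$. The reflection law says that $e_j$ is the unit bisector of the directions from $p_j$ to $p_{j-1}$ and to $p_{j+1}$. The angle between these directions is close to $0$ or to $\pi/2$, so the bisector is a smooth function of the three points.

The law therefore has the form $e=T(e)$, where
\begin{equation}\label{eq:contr}
|T(e)_j-T(e')_j|\le\lambda\max_{|i-j|\le1}|e_i-e'_i|,\qquad\lambda=C\varepsilon .
\end{equation}
Take $\varepsilon$ so small that $\lambda<1/4$. Then $T$ has a unique fixed point. It defines a billiard trajectory, since a segment between two of the discs misses the third.

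Suppose that $\omega_k=\omega'_k$ for $|k|\le N$. Applying \eqref{eq:contr} $2N$ times, we find that $e_0$ and $e_1$ differ from $e'_0$ and $e'_1$ by at most $2\lambda^{2N}$. This proves continuity.

The line $L(\omega)$ has an equation $u=k_0+k_1w$, with $k_1$ close to $\pm1$. By the last estimate, the set $E$ of all pairs $(k_0,k_1)$ is covered by $2^{2N+1}$ sets of diameter at most $C\lambda^{2N}$. So $E\times E$ is covered by $4^{2N+1}$ sets whose diameters have sum at most $C(4\lambda)^{2N}$. This tends to $0$, and hence $E\times E$ has zero one-dimensional Hausdorff measure.

The line $L(\omega)$ determines $p_0$ and $p_1$, hence the whole trajectory, and hence $\omega$. Thus different sequences give different lines. Two of these lines can meet only if $k_1\ne k'_1$, and then they meet at
\[
w=-\frac{k_0-k'_0}{k_1-k'_1}.
\]
This is a locally Lipschitz function on $\{k_1\ne k_1'\}$. Its values on $E\times E$ therefore form a set of measure zero.
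\end{proof}

The last step is the familiar argument that a typical projection is injective on a set of small box dimension; compare \cite{Mane}.

Fix $\tau$ as in Lemma~\ref{l6}, with $|\tau|<\varepsilon$. We fold the plane along the line $w=\tau$. Let $A'$ be the mirror image of $A$ in this line. Let $M$ be a smooth convex body in $\{w\le\tau\}$ whose boundary contains the segment $[-2,2]\times\{\tau\}$. Put
\[
D=A'\cup B_+\cup B_-\cup M .
\]
The trajectory with code $\omega$ folds into a billiard trajectory $\gamma_\omega$ outside $D$, which visits
\[
\dots,\ A',\ M,\ B_{\omega_0},\ M,\ A',\ M,\ B_{\omega_1},\ M,\ A',\ \dots
\]
Folding has not changed the dynamics, so the lines $L(\omega)$ do not depend on $\tau$. This is why we were free to choose $\tau$ after them.

Let $\Sigma\subset\partial D$ be the set of all vertices of the trajectories $\gamma_\omega$ with $\omega\in Y$. It is compact, by continuity and the shift invariance of $Y$.

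\begin{lemma}\label{l7}
Let $\varepsilon$ be small enough. A bounded polygonal ray outside $D$ whose vertices all lie in $\Sigma$ is a time translate of $\gamma_\omega$ for some $\omega\in Y$.
\end{lemma}

\begin{proof}
The set $\Sigma$ lies within $O(\varepsilon)$ of the five points
\[
a'=(0,1),\qquad m_\pm=(\pm1,0),\qquad b_\pm=(\pm3,2).
\]
The ray has infinitely many vertices in both time directions. Consecutive vertices lie on different components of $D$, since the components are convex. At each vertex, the directions to the two neighboring vertices are symmetric about the normal. We measure directions from the positive $u$-axis.

At a point of $\Sigma$ near $b_+$, the normal has direction close to $225^\circ$. The directions from $b_+$ to $m_+,m_-,a',b_-$ are approximately $225^\circ$, $207^\circ$, $198^\circ$, $180^\circ$. So both neighbors of such a vertex are near $m_+$.

At a point of $\Sigma$ near $m_+$, the normal has direction $90^\circ$. The directions from $m_+$ to $b_+,a',b_-$ are approximately $45^\circ$, $135^\circ$, $153^\circ$. So one neighbor is near $b_+$ and the other is near $a'$.

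The same conclusions hold with the signs exchanged. Hence the ray is made of blocks $a',m_\pm,b_\pm,m_\pm$, with a constant sign in each block. After unfolding, the uniqueness in Lemma~\ref{l6} shows that it is $\gamma_\omega$ for some $\omega\in\{+,-\}^\Z$.

The point where $L(\omega)$ meets $w=\tau$ is a vertex of this ray, so it belongs to $\Sigma$. It therefore lies on a segment of an unfolded trajectory whose code is in $Y$. Since $Y$ is invariant under shift and reversal, this segment spans a line $L(\omega')$ with $\omega'\in Y$. By the choice of $\tau$, we have $\omega=\omega'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Regard the plane as a subspace of $\R^{n-1}$. If $n>3$, replace the discs by balls with the same centers and radii. Also replace $M$ by a smooth convex body in $\{w\le\tau\}$ whose boundary contains a neighborhood of the same segment in the hyperplane $w=\tau$. We keep the letter $D$ for the union. The normals at points of $\Sigma$ do not change. A polygonal ray with vertices in $\Sigma$ stays in the plane, so Lemma~\ref{l7} still applies.

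Choose a smooth function $G$ with regular value $0$ such that $D=\{G\le0\}$ and $G=|x|^2$ outside a compact set. Choose a bounded smooth function $P\ge0$ with zero set $\Sigma$; such a function exists for every closed set. Let $K$ be the obstacle of Lemma~\ref{l4}. By \eqref{eq:F}, its section by $z=0$ is $D$, and at the points of $\Sigma$ its normal is the normal of $D$. So every $\gamma_\omega$ with $\omega\in Y$ is a trapped ray of $K$.

Conversely, let $\gamma$ be a trapped ray of $K$. By Lemma~\ref{l3}, it is a ray outside $D$ whose measure is concentrated on $\gamma^{-1}(\Sigma)$. Apply Lemma~\ref{l1}(b), taking for $f$ the signed distance to a component of $D$. It shows that $\gamma$ is polygonal. By Lemma~\ref{l7}, $\gamma$ is a time translate of some $\gamma_\omega$ with $\omega\in Y$.

The map sending $\omega$ to the position and velocity of $\gamma_\omega$ as it leaves $A'$ is continuous and injective on the compact set $Y$. It conjugates the shift to the return map to $A'$, and the return time is continuous and positive.
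\end{proof}

\section{Constructing an algebraic obstacle}

We now prove Theorem~\ref{t4}. Write $x=(\xi,y,\zeta)\in\R^2\times\R\times\R^{n-4}$, and put
\[
G_*=\frac{21}{20}-y^2-\frac{|\xi|^2}{20},\qquad
P_*=(|\xi|^2-1)^2+(y^2-1)^2+|\zeta|^2 .
\]
The zero set $\Sigma$ of $P_*$ consists of the two circles $|\xi|=1$, $y=\pm1$, $\zeta=0$. On these circles $G_*=0$ and $\nabla G_*\ne0$.

Choose $G$ and $P$ as in Lemma~\ref{l4}, with $G=G_*$ near $\conv\Sigma$ and $P=P_*$ near $\Sigma$. Let $\tilde K$ be the obstacle of Lemma~\ref{l5}.

\begin{lemma}\label{l8}
Let $\theta_0=\arccos(9/10)$. If $\tilde F$ is close enough to $F$, the trapped rays of $\tilde K$ are exactly the polygonal lines that alternate between the two circles and whose polar angle changes at each step by $\theta_0$, always in the same sense.
\end{lemma}

\begin{proof}
Let $\gamma$ be a trapped ray. By Lemmas~\ref{l3} and~\ref{l2}(a), it lies in $\conv\Sigma$, and $m$ is concentrated on $\gamma^{-1}(\Sigma)$. Apply Lemma~\ref{l1}(b) with $f=1\mp y$ near the circle $y=\pm1$. It shows that $\gamma$ is polygonal.

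Consider a vertex on the circle $y=1$; the other circle is symmetric. Use the frame formed by the radial direction, the tangent to the circle, and the $y$-axis. In this frame the normal is a positive multiple of $-(\frac1{20},0,1)$. Let $U,U'$ be the unit vectors from the vertex to its two neighbors. The reflection law says that
\begin{equation}\label{eq:law}
U+U'=-c\,\big(\tfrac1{20},0,1\big),\qquad c>0 .
\end{equation}

If a neighbor lies on the circle $y=-1$, at relative polar angle $\theta$, then
\[
U=\frac{(-d,\ \sin\theta,\ -2)}{\ell},\qquad
d=1-\cos\theta,\qquad \ell=\sqrt{2d+4}\in[2,2\sqrt2].
\]
If a neighbor lies on the circle $y=1$, the corresponding unit vector has negative first component and zero third component. By \eqref{eq:law}, the two neighbors cannot both be of this kind.

Suppose that just one of them is, say the one in direction $U'$. The second components of $U$ and $U'$ cancel, so they have absolute value at most $1/2$. The first component of $U+U'$ then has absolute value at least $\sqrt3/2$, and the third has absolute value at most $1$. This contradicts \eqref{eq:law}.

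So both neighbors lie on the circle $y=-1$, and \eqref{eq:law} becomes
\[
\frac{\sin\theta}{\ell}=-\frac{\sin\theta'}{\ell'},\qquad
\frac{d/\ell+d'/\ell'}{1/\ell+1/\ell'}=\frac1{10}.
\]
The second expression is a weighted mean of $d$ and $d'$, and both weights are at least $1/(1+\sqrt2)>2/5$. Hence $d,d'<1/4$. The function
\[
\frac{\sin^2\theta}{\ell^2}=\frac{d(2-d)}{2d+4}
\]
is strictly increasing in $d$ on $[0,1/4]$. It follows that $d=d'=1/10$, and so $\theta=-\theta'=\pm\theta_0$.

Conversely, the polygonal lines in the statement satisfy \eqref{eq:law}. Along each of their segments $F=G_*$ is strictly concave and vanishes at both ends. So it is positive in between, and its two zeros are simple. These segments form a compact family, and $\tilde F$ also vanishes at their ends. Hence $\tilde F$ is positive inside all of them when it is close enough to $F$. These lines are therefore rays of $\tilde K$.
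\end{proof}

For each of the two senses of rotation, these rays fill a torus in the phase space. The return map to the circle $y=1$ is the rotation by $2\theta_0$ or $-2\theta_0$. The number $2\cos\theta_0=9/5$ is not an algebraic integer, so $\theta_0/\pi$ is irrational. This proves Theorem~\ref{t4} and completes the proof of Theorem~\ref{t1}.

\section{Constructing a periodic ray in the plane}

To prove Theorem~\ref{t2}, it suffices to find a segment in $\overline\Omega$ that meets $\partial K$ perpendicularly at both ends. We obtain it by pushing a chord toward the trapped ray. This is a version, for chords, of the curve shortening arguments of Birkhoff and Bangert \cite{Bangert}. Conditions on perpendicular chords also appear in the construction of multipliers for plane obstacles by Morawetz, Ralston and Strauss \cite{MRS}. The proof below is self-contained and allows gliding rays and tangencies of any order.

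If $K$ is disconnected, take a shortest segment between different components. So assume that $K$ is connected. Then $\partial K$ is a single closed curve. Parameterize it by arc length as $b(s)$, with $\Omega$ on the left.

Let $\Gamma$ be the closure of the image of a trapped ray. It is compact and connected, and it meets $\partial K$. By Lemma~\ref{l2}(b) and (c), it lies in the interior of $\conv K$.

A \emph{chord} is a segment with distinct endpoints on $\partial K$ and with interior in $\Omega$. Together with one arc $b([\alpha,\beta])$, it bounds a closed Jordan domain whose interior lies in $\Omega$. We call this domain its \emph{pocket}. If $e$ is the unit vector from $b(\alpha)$ toward $b(\beta)$, the pocket adjoins the chord on the right of $e$. A connected subset of $\overline\Omega$ that misses the chord lies either in the pocket or outside it.

\begin{definition}\rm
A \emph{lid} is a chord that misses $\Gamma$, whose pocket contains $\Gamma$, and for which
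\begin{equation}\label{eq:lid}
\ip{b'(\alpha)}{e}\ge0,\qquad\ip{b'(\beta)}{e}\ge0 .
\end{equation}
Its \emph{size} is $\beta-\alpha$.
\end{definition}

Lids exist. Take a point of $\Gamma\cap\partial K$, and the maximal open arc of $\partial K$ that contains it and lies in the interior of $\conv K$. The ends of this arc are joined by a chord on the boundary of $\conv K$, and $b'(\alpha)=b'(\beta)=e$ for this chord.

Starting from it, choose lids $\sigma_k$ with nested pockets $\Pi_k$. We require the size of $\sigma_{k+1}$ to be within $1/k$ of the infimum of the sizes of lids whose pockets lie in $\Pi_k$. The corresponding intervals $[\alpha_k,\beta_k]$ decrease to an interval $[\alpha,\beta]$. We have $\alpha<\beta$, since otherwise the pockets would shrink to a point.

Put $\Pi=\bigcap\Pi_k$ and $\sigma=[b(\alpha),b(\beta)]$. Then $\Pi$ contains both $\Gamma$ and $\sigma$, the inequalities \eqref{eq:lid} hold for $\sigma$, and
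\begin{equation}\label{eq:min}
\text{every lid whose pocket lies in $\Pi$ has size at least $\beta-\alpha$.}
\end{equation}
Choose coordinates in which $\sigma$ is horizontal and $e=(1,0)$. The interior of $\sigma$ may touch $\partial K$.

\begin{lemma}\label{l9}
{\rm(a)} Near an interior point $q$ of $\sigma$, the set $\Pi$ lies on or below $\sigma$. If $q\in\partial K$, then $\nu(q)=(0,1)$.

{\rm(b)} Put $p=b(\alpha)$ and $T=b'(\alpha)$. Near $p$, the set $\Pi$ lies in the half-plane $\ip{y-p}{T}\ge0$. If $\ip{T}{e}>0$, then $p+r\nu(p)\notin\Pi$ for small $r>0$. The same holds at $b(\beta)$, with $T$ and $e$ replaced by $-b'(\beta)$ and $-e$.
\end{lemma}

\begin{proof}
(a) If $q\in\partial K$, then $\partial K$ is tangent to $\sigma$ at $q$, because $\sigma\subset\overline\Omega$. Take a small rectangle around $q$ in which $\Omega$ is either the whole rectangle or one side of a graph. For large $k$, the chord $\sigma_k$ cuts the part of $\overline\Omega$ in this rectangle into two connected pieces. The lower piece lies in $\Pi_k$, and the upper piece lies outside $\Pi_k$. Letting $k\to\infty$ gives the first assertion.

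If $q\in\partial K$ and $K$ were above the graph, then $q$ would lie in the upper piece. This contradicts $q\in\Pi_k$.

(b) Take a small square centered at $p$ with sides parallel to $T$ and $\nu(p)$. For large $k$, consider the points $y\in\overline\Omega$ of this square with
\[
\ip{y-b(\alpha_k)}{b'(\alpha_k)}<0 .
\]
They form a connected set, which misses $\sigma_k$ by \eqref{eq:lid}. This set contains points $b(s)$ with $s$ slightly smaller than $\alpha_k$, so it lies outside $\Pi_k$. Letting $k\to\infty$ gives the first assertion.

If $\ip{T}{e}>0$ and $r>0$ is small, the segment from $p+r\nu(p)$ to $p+r\nu(p)-rT$ lies in $\Omega$ and misses $\sigma$. For large $k$ it also misses $\sigma_k$. Its second endpoint is outside $\Pi_k$, and hence so is the first. The other end of $\sigma$ is treated in the same way.
\end{proof}

\begin{lemma}\label{l10}
The segment $\sigma$ is perpendicular to $\partial K$ at both ends.
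\end{lemma}

\begin{proof}
\emph{Case 1: $\Gamma$ meets $\sigma$.} By Lemma~\ref{l2}(c), some ray contained in $\Pi$ meets $\sigma$. By Lemmas~\ref{l9}(a) and~\ref{l1}(a), a ray in $\Pi$ that meets the interior of $\sigma$ moves along $\sigma$ until it reaches an endpoint. So we may assume that the ray passes through an endpoint, say $p=b(\alpha)$.

Let $v_-$ and $v_+$ be its velocities before and after $p$. Their tangential components are equal. By Lemma~\ref{l9}(b), $\ip{v_+}{T}\ge0\ge\ip{v_-}{T}$. Hence these components vanish, and the ray leaves $p$ along $\nu(p)$.

The ray stays in $\Pi$, so Lemma~\ref{l9}(b) gives $\ip{T}{e}=0$. Thus $e=\nu(p)$, and the ray runs along $\sigma$ to the other endpoint. The same argument shows that $\sigma$ is perpendicular to $\partial K$ there.

\emph{Case 2: $\Gamma$ misses $\sigma$.} We first show that $\sigma$ is a lid. The points of $\sigma\cap\partial K$ lie in $\Pi\cap\partial K=b([\alpha,\beta])$. They occur in the same order along $\sigma$ and along this arc. Indeed, for large $k$, any two such points in the interior of $\sigma$ are joined to $\sigma_k$ by disjoint short vertical segments. These are crosscuts of the Jordan domain $\Pi_k$, so their endpoints do not interlace.

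Take $b(s_0)\in\Gamma$ with $s_0\in(\alpha,\beta)$. Let $(\alpha',\beta')$ be the maximal subinterval of $(\alpha,\beta)$ containing $s_0$ on which $b$ avoids $\sigma$. By the order property, $\sigma'=[b(\alpha'),b(\beta')]$ is a chord with direction $e$. The chord and its arc lie in every $\Pi_k$, so its pocket lies in $\Pi$. The pocket contains $b(s_0)$, and hence contains $\Gamma$.

At an endpoint of $\sigma'$ that is interior to $\sigma$, we have $b'=e$ by Lemma~\ref{l9}(a). Thus $\sigma'$ satisfies \eqref{eq:lid} and is a lid. By \eqref{eq:min}, $\sigma'=\sigma$.

Now suppose that $\sigma$ is not perpendicular at one end, say $\ip{b'(\alpha)}{e}>0$. If also $\ip{b'(\beta)}{e}>0$, translate the line of $\sigma$ slightly downward. If $\ip{b'(\beta)}{e}=0$, rotate it slightly about $b(\beta)$, so that its left part moves downward. Let $\sigma''$ be the chord on the new line that passes below the midpoint of $\sigma$.

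This chord does not cross $\sigma$, so it lies in the pocket of $\sigma$. As the displacement tends to zero, its endpoints tend to those of $\sigma$. They cannot stop short, because the interior of $\sigma$ lies in $\Omega$. They cannot go beyond, by Lemma~\ref{l9}(b). In the case of rotation, the right endpoint is $b(\beta)$ itself.

The strict inequalities in \eqref{eq:lid} persist for $\sigma''$. In the case of rotation $b'(\beta)=(0,1)$, and the new direction has positive second component, so the inequality at $\beta$ holds too. Also, $\sigma''$ misses $\Gamma$, and its pocket contains $b(s_0)$ and lies in $\Pi$. So $\sigma''$ is a lid. Its left endpoint is not $b(\alpha)$, and therefore its size is smaller than $\beta-\alpha$. This contradicts \eqref{eq:min}.
\end{proof}

The motion back and forth along $\sigma$ is a periodic ray with two reflections per period. Theorem~\ref{t2} is proved.

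\begin{thebibliography}{99}

\bibitem{AIK} T.~Arai, T.~Inaba and Y.~Kano. Reeb orbits trapped by Denjoy minimal sets. arXiv:1405.0654.

\bibitem{Bangert} V.~Bangert. Closed geodesics on complete surfaces. \emph{Math. Ann.} 251 (1980).

\bibitem{BR} V.~Bangert and N.~R\"ottgen. Isoperimetric inequalities for minimal submanifolds in Riemannian manifolds: a counterexample in higher codimension. \emph{Calc. Var. Partial Differential Equations} 45 (2012).

\bibitem{BGR} C.~Bardos, J.-C.~Guillot and J.~Ralston. La relation de Poisson pour l'\'equation des ondes dans un ouvert non born\'e. Application \`a la th\'eorie de la diffusion. \emph{Comm. Partial Differential Equations} 7 (1982).

\bibitem{EH} Y.~Eliashberg and H.~Hofer. A Hamiltonian characterization of the three-ball. \emph{Differential Integral Equations} 7 (1994).

\bibitem{GRZ} H.~Geiges, N.~R\"ottgen and K.~Zehmisch. Trapped Reeb orbits do not imply periodic ones. \emph{Invent. Math.} 198 (2014); arXiv:1309.4982.

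\bibitem{Gr} C.~Grillenberger. Constructions of strictly ergodic systems I. Given entropy. \emph{Z. Wahrscheinlichkeitstheorie verw. Gebiete} 25 (1973).

\bibitem{Ikawa} M.~Ikawa. Decay of solutions of the wave equation in the exterior of several convex bodies. \emph{Ann. Inst. Fourier} 38 (1988).

\bibitem{Mane} R.~Ma\~n\'e. On the dimension of the compact invariant sets of certain non-linear maps. \emph{Lecture Notes in Math.} 898, Springer, 1981.

\bibitem{MS} R.~Melrose and J.~Sj\"ostrand. Singularities of boundary value problems I, II. \emph{Comm. Pure Appl. Math.} 31 (1978) and 35 (1982).

\bibitem{MSZ} Z.~Mitchell, G.~Simon and X.~Zhao. Trapping light rays aperiodically with mirrors. \emph{Involve} 5 (2012).

\bibitem{Mor} C.~S.~Morawetz. The decay of solutions of the exterior initial-boundary value problem for the wave equation. \emph{Comm. Pure Appl. Math.} 14 (1961).

\bibitem{MRS} C.~S.~Morawetz, J.~V.~Ralston and W.~A.~Strauss. Decay of solutions of the wave equation outside nontrapping obstacles. \emph{Comm. Pure Appl. Math.} 30 (1977).

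\bibitem{OM} C.~O'Malley. On the trapping of ray families by mirrors. arXiv:2609.03257.

\bibitem{PS} V.~Petkov and L.~Stoyanov. \emph{Geometry of the Generalized Geodesic Flow and Inverse Spectral Problems}. Second edition, Wiley, 2017.

\bibitem{Ralston} J.~V.~Ralston. Solutions of the wave equation with localized energy. \emph{Comm. Pure Appl. Math.} 22 (1969).

\end{thebibliography}

\end{document}
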